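\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[algo2e,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\E{\textsf{E}}
\def\Exp{\textsf{Exp}}
\def\OPT{\textsf{OPT}}
\def\dist{\textsf{dist}}
\def\Rec{\textsf{Records}}
\def\one{\mathbf{1}}

\title{One-Pass Sketches for Facility Location\\ with Concave Sublinear Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study streams of points from a metric space and the task of estimating
their optimal \emph{facility location} cost: a fixed price for each open
facility, plus the distance from each point to its facility. In
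high-dimensional Euclidean space, a constant-factor estimate in small space was
known with two passes, or with one pass in random order. For one pass in
arbitrary order, the best known factor was $O(d/\log d)$. Our main result is a
one-pass constant-factor algorithm for insertion-only streams in arbitrary
order. It stores $O(\log n)$ points, and it works in every metric space because
it accesses points only through their distances. The guarantee extends to
facilities whose price is any concave sublinear function of their load, to
powers of the distance, and, with $O(\log^2 n)$ points, to sliding windows. The
design lifts to metric spaces the exponential marking that Cohen and Geri used
for concave sublinear functions of key frequencies.
\end{abstract}

\section{Introduction}

A dataset of $n$ points from a metric space $(X,\dist)$ arrives as a stream, in
an arbitrary order. In \emph{uniform facility location} we may open facilities
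anywhere in $X$ at a price $\lambda$ each, and every point pays its distance to
the nearest open facility. The optimal total cost measures how well the data
can be clustered when the number of clusters is not fixed in advance. An
optimal solution may have $\Omega(n)$ facilities, so a small sketch cannot hold
one. The goal, since the work of Indyk~\cite{Indyk}, has been to estimate the
optimal \emph{cost}.

For points in the grid $\{1,\ldots,\Delta\}^d$, the space we would like to use
is $\mathrm{poly}(d\log\Delta)$ bits. Czumaj, Filtser, Jiang, Krauthgamer,
Vesel\'y, and Yang~\cite{CFJKVY} obtained a constant factor in this space with
two passes, and also with one pass when the order is random. For one pass in
arbitrary order they obtained a factor of $O(d/\log d)$, and a constant factor
remained open. As far as we know, nothing better was available even for streams
without deletions.

The difficulty is easy to describe. The optimal cost is roughly a sum of
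per-point contributions, each determined by the number of points in the balls
around that point. With two passes we can sample a few points and then count
their neighbors. With one pass, a sampled point sees only the neighbors that
come after it. The last points of a dense cluster then look isolated, and they
do so at each of $\log n$ scales.

\paragraph{Concave Sublinear Costs.}
We treat a more general problem, in which a facility that serves $\nu$ points
costs $f(\nu)$ for a concave sublinear function $f$~\cite{HMM}. Uniform
facility location is the case $f(\nu)=\lambda$ for $\nu\geq1$. Other examples
are economies of scale $f(\nu)=\nu^{p}$ with $p\leq1$, linear service costs
$f(\nu)=\lambda+\beta\nu$, and caps $f(\nu)=\min\{\lambda,\beta\nu\}$, which let
a point pay a penalty $\beta$ instead of being served.

Suppose that the points occupy locations that are very far apart, with $\nu_x$
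points at location $x$. The optimal cost is then $\sum_x f(\nu_x)$, the
statistic studied by Cohen~\cite{Cohen} and by Cohen and Geri~\cite{CG}. Their
idea is to write $f$ as a mixture of \emph{soft caps} $1-e^{-\nu t}$ and to give
each data element a fresh exponential mark. A key of frequency $\nu$ has a mark
below $t$ with probability exactly $1-e^{-\nu t}$, so the statistic becomes a
mixture of distinct counts. We carry this idea from keys to metric balls.

\paragraph{Our Contribution.}
We give a one-pass sketch that estimates the optimal cost within an absolute
constant factor, for every metric space, every concave sublinear $f$, and every
order of insertions. For constant failure probability it holds $O(\log n)$
points and $O(\log n)$ additional words, and each update takes $O(\log n)$
distance evaluations. On the Euclidean grid, with $\log n=O(d\log\Delta)$, this
is $\mathrm{poly}(d\log\Delta)$ bits. This answers the question above for
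insertion-only streams. The constant cannot be made arbitrarily close to $1$,
since a factor below $1.085$ requires space exponential in a power of
$d$~\cite{CFJKVY}.

The sketch also handles connection costs $\dist^z$ for any fixed $z\geq1$. With
$O(\log^2n)$ points it answers queries about any suffix of the stream. As a
consequence of the main result, we obtain bicriteria constant-factor estimates
of the $k$-median and $k$-means costs in space that does not depend on $k$.

We pair each threshold on the marks with a radius. The analogue of a distinct
key is a \emph{leader}: a marked point that is not followed by another marked
point within that radius. Leaders can be sampled in one pass, but a tight
cluster has a leader at every scale. To count such a cluster once, each leader
follows one further point, its \emph{heir}, which is the candidate leader of the
same cluster at the next coarser scale. The link to the heir breaks only when
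the data branches at that scale, and a counting argument on nets shows that the
total amount of branching is paid for by the optimal solution.

There are three limitations. The sketch does not support deletions, for which
the question remains open. It depends on the order of the stream and is not
composable. Finally, the constant is large (below $20{,}000$ for $z=1$), and we
have not tried to optimize it.

Section~\ref{sec:prelim} sets up the scales and marks. Two building blocks
follow. Section~\ref{sec:leaders} defines a statistic of leaders and heirs and
bounds it deterministically, and Section~\ref{sec:expect} shows that its
expectation approximates the optimal cost. Section~\ref{sec:sketch} presents
the sketch, the main theorem, and the extensions.

\paragraph{Related Work.}
Indyk~\cite{Indyk} gave an $O(d\log^2\Delta)$-approximation in
$\mathrm{poly}(d\log\Delta)$ space. Lammersen and Sohler~\cite{LS} obtained a
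constant factor in constant dimension, and Czumaj et al.~\cite{CLMS} a factor
of $1+\varepsilon$ in the plane. The closest work is~\cite{CFJKVY}. In addition
to the results above, it gives a one-pass $O(1/\varepsilon)$-approximation with
space about $n^{\varepsilon}$. These algorithms partition Euclidean space and
apply linear sketches to the parts, which lets them support deletions in
arbitrary-order streams. Online and incremental algorithms~\cite{Meyerson,Fotakis}
work in general metrics and produce a solution, but they store all of its
facilities.

Several of our ingredients are known. Meyerson~\cite{Meyerson} opens a facility
with probability proportional to distance, which is related to our pairing of
marks and radii. The local radii of Section~\ref{sec:radii} are a discretized
form of those of Mettu and Plaxton~\cite{MP}, whose sum was shown to approximate
the cost by B\u{a}doiu et al.~\cite{BCIS}. Sampling items and discarding them
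when later items conflict with them has been used for matchings~\cite{CJMM},
independent sets~\cite{CDK}, and distinct elements~\cite{CVM}. Our sliding
window buffers follow Gibbons and Tirthapura~\cite{GT}, and Lemma~\ref{lem:nets}
is a form of the familiar fact that compressed net-trees have linear
size~\cite{HM}. The new part is the statistic built from heirs and its analysis.
All the lemmas we use are proved here.

\section{Preliminaries}\label{sec:prelim}

The input is a sequence $P$ of $n$ points of $X$, where $1\leq n\leq N$ and the
bound $N\geq2$ is known. Repeated points are treated as different elements of
$P$. An algorithm may store points and evaluate the distance between two points
that it holds. We write $B(p,r)=\{q\in P:\dist(p,q)\leq r\}$.

Fix $z\geq1$ and a function $f$ that is positive on the positive integers. We
assume only that
\[
 f(\nu)\text{ is nondecreasing}\qquad\text{and}\qquad
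 \varphi(\nu):=f(\nu)/\nu\text{ is nonincreasing.}
\]
Every nonzero concave sublinear function qualifies. A \emph{solution} is a
partition of $P$ into clusters $C$ with centers $y_C\in X$, and its cost is
\[
 \sum_C\Big(f(|C|)+\sum_{p\in C}\dist(p,y_C)^z\Big).
\]
The minimum cost is $\OPT$.\footnote{If the infimum is not attained, apply the
proofs to a sequence of solutions whose costs tend to it.} After dividing $f$ by
$f(1)$ and the distances by $f(1)^{1/z}$, we may assume $f(1)=1$. We extend $f$
to $[1,N]$ by linear interpolation. This preserves both monotonicity properties
and makes $\varphi$ continuous.

\subsection{Scales and Soft Caps}

For an integer $j$, define the radius $\rho_j=2^{-j}$ and the per-point cost
$c_j=\rho_j^z$. Let $J_N$ be the largest $j$ with $\varphi(N)\leq c_j$. Since
$1/N\leq\varphi(N)\leq1$, we have $0\leq J_N\leq\log_2N$. For $0\leq j\leq J_N$
define
\[
 s_j=\min\{\nu\in[1,N]:\varphi(\nu)\leq c_j\},\qquad w_j=f(s_j),\qquad
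 a_j=w_j-w_{j-1},
\]
with $w_{-1}=0$. Thus $s_j$ is the load at which the facility cost per point
matches the cost of traveling distance $\rho_j$. For uniform facility location
with $z=1$, we have $s_j=2^j$ and $w_j=1$.

The analysis uses only the scales $0,\ldots,J$, where $J$ is the largest $j$
with $\varphi(n)\leq c_j$. They define a mixture of soft caps,
\[
 \tilde f(\nu):=\sum_{j=0}^{J}a_j\big(1-e^{-\nu/s_j}\big).
\]

\begin{lemma}\label{lem:scales}
The scales have the following properties.
\begin{enumerate}
\item[(a)] $w_j=s_jc_j$, $w_0=1$, $a_j\geq0$, and $s_{j+1}\geq2s_j$.
\item[(b)] $s_j\leq n$ if and only if $j\leq J$. Moreover,
  $w_J\leq f(n)\leq\OPT$ and $nc_J\leq2^z\,\OPT$.
\item[(c)] $\tilde f(\nu)\leq3f(\nu)$ for $1\leq\nu\leq n$.
\end{enumerate}
\end{lemma}

Appendix~\ref{app:prelim} contains the proof.

\subsection{Exponential Marks}

Each point $p$ draws an independent \emph{mark} $Y_p\sim\Exp(1)$ when it
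arrives. The marks define nested samples
\[
 P_j=\{p\in P:Y_p\leq1/s_j\},\qquad P_0\supseteq P_1\supseteq\cdots .
\]
For every fixed $C\subseteq P$,
\begin{equation}\label{eq:softcap}
 \Pr[C\cap P_j\neq\emptyset]=1-e^{-|C|/s_j}.
\end{equation}
In~\cite{Cohen,CG} this identity is applied to the elements of one key. We
apply it to balls and to the clusters of an optimal solution, neither of which
the algorithm has to identify.

\subsection{Local Radii}\label{sec:radii}

For $p\in P$, let $j(p)$ be the smallest $j\in\{0,\ldots,J\}$ such that
$|B(p,\rho_j)|\leq s_j$. If there is none, let $j(p)=J+1$. The \emph{local
radius} of $p$ is $r_p=\rho_{j(p)}$.

\begin{lemma}\label{lem:radii}
$\OPT\leq(2^z+4^z)\sum_{p\in P}r_p^z$.
\end{lemma}

The proof, in Appendix~\ref{app:prelim}, is a greedy construction in the style
of~\cite{MP}.

\section{Leaders and Heirs}\label{sec:leaders}

Throughout this section the marks are fixed, and all statements are
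deterministic.

\begin{definition}\label{def:leader}
A point $q\in P_j$ is a \emph{$j$-leader} if no later point of $P_j$ is within
distance $\rho_j$ of $q$. The set of $j$-leaders is $\Lambda_j$.

For $j\geq1$, the \emph{heir} of a $j$-leader $q$ is the last point of
$P_{j-1}\cap B(q,\rho_j/2)$. This set contains $q$, so the heir is $q$ or a
later point. The $j$-leader $q$ is \emph{attached} if its heir is a
$(j-1)$-leader, and \emph{detached} otherwise.
\end{definition}

Whether $q$ is a leader, and whether it is attached, depend only on $q$ and the
points after it. Two $j$-leaders are more than $\rho_j$ apart. In particular,
different $j$-leaders have different heirs.

For $q\in\Lambda_j$, let $v(q,j)=a_j$ if $j=0$ or $q$ is attached, and let
$v(q,j)=w_j$ if $q$ is detached. In either case $0\leq v(q,j)\leq w_j$. Our
statistic is
\[
 \Phi:=\sum_{j=0}^{J}\ \sum_{q\in\Lambda_j}v(q,j).
\]
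If the distinct locations in $P$ are more than $1$ apart, then no leader is
detached, and $|\Lambda_j|$ is the number of distinct locations in $P_j$. In
that case $\E[\Phi]=\sum_x\tilde f(\nu_x)$ by~\eqref{eq:softcap}, and we recover
the mixture of distinct counts of~\cite{Cohen,CG}.

We first bound $\Phi$ from below. Call a point $p$ \emph{$j$-isolated} if
$p\in P_j$, no other point of $P_j$ lies in $B(p,\rho_j)$, and either $j=J$ or
$p\notin P_{j+1}$.

\begin{lemma}\label{lem:isolated}
If $I_j$ is the number of $j$-isolated points, then
$\Phi\geq\sum_{j=0}^Jw_jI_j$.
\end{lemma}
\begin{proof}
For $1\leq j\leq J$, let $A_j$ be the number of attached $j$-leaders, and put
$A_{J+1}=0$. Then
\[
 \Phi=\sum_{j=0}^Jw_j|\Lambda_j|-\sum_{j=1}^Jw_{j-1}A_j
     =\sum_{j=0}^Jw_j\big(|\Lambda_j|-A_{j+1}\big).
\]
A $j$-isolated point $p$ is a $j$-leader, which gives $|\Lambda_J|\geq I_J$. For
$j<J$, the heirs of the attached $(j+1)$-leaders are $A_{j+1}$ different members
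of $\Lambda_j$. A $j$-isolated point $p$ is not among them, because
$B(p,\rho_j)$ contains no point of $P_{j+1}$. Hence
$|\Lambda_j|-A_{j+1}\geq I_j$.
\end{proof}

The upper bound compares $\Phi$ with any collection of points that approximates
all the samples, each at its own radius.

\begin{definition}\label{def:cover}
A \emph{cover} is a finite multiset $G$ of points of $X$, each with a
\emph{height} in $\{0,\ldots,J\}$, with the following property. Let $G_j$
consist of the members of height at least $j$. Then for every $0\leq j\leq J$,
every point of $P_j$ is within distance $\rho_j/16$ of $G_j$. The \emph{weight}
of the cover is
\[
 W=\sum_{g\in G}w_{\mathrm{height}(g)}=\sum_{j=0}^Ja_j|G_j| .
\]
\end{definition}

We need the fact that a finite set can branch only a linear number of times,
summed over all scales. It holds in every metric space and is proved in
Appendix~\ref{app:leaders}.

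\begin{lemma}\label{lem:nets}
Every finite $H\subseteq X$ has subsets $Z_1,Z_2,\ldots$ such that each point of
$H$ is within distance $\rho_j/8$ of $Z_j$, and
\[
 \sum_{j\geq1}|Z_j^*|\leq12|H|,
\]
where $Z_j^*$ is the set of points of $Z_j$ that have another point of $Z_j$
within distance $3\rho_j$.
\end{lemma}

\begin{theorem}\label{thm:cover}
Let $G$ be a cover of weight $W$. Then $\Phi\leq13W$. In addition, for $j\leq J$,
every prefix of the stream has at most $|G_j|$ leaders at scale $j$.
\end{theorem}
\begin{proof}
The $j$-leaders of a prefix belong to $P_j$ and are more than $\rho_j$ apart. No
two of them can be within $\rho_j/16$ of the same member of $G_j$. This proves
the second statement, and in particular $|\Lambda_j|\leq|G_j|$.

Let $D_j$ be the number of detached $j$-leaders. We claim that
\begin{equation}\label{eq:detached}
 \sum_{j=i+1}^{J}D_j\leq12|G_i|\qquad\text{for every }0\leq i\leq J.
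\end{equation}
Apply Lemma~\ref{lem:nets} to the set of points in $G_i$, and fix $j>i$. Every
point $p\in P_{j-1}$ is within $\rho_{j-1}/16=\rho_j/8$ of
$G_{j-1}\subseteq G_i$. We can therefore choose $\pi(p)\in Z_j$ with
$\dist(p,\pi(p))\leq\rho_j/4$.

Let $q$ be a detached $j$-leader with heir $h$. As $h$ is not a $(j-1)$-leader,
some $p\in P_{j-1}$ arrives after $h$ and has $\dist(p,h)\leq2\rho_j$. As $h$ is
the last point of $P_{j-1}$ in $B(q,\rho_j/2)$, the point $p$ is outside that
ball. So
\[
 \rho_j/2<\dist(p,q)\leq5\rho_j/2 .
\]
It follows that $\pi(p)\neq\pi(q)$ and $\dist(\pi(p),\pi(q))\leq3\rho_j$, that
is, $\pi(q)\in Z_j^*$. The map $\pi$ is injective on $\Lambda_j$, since
$j$-leaders are more than $\rho_j$ apart. Thus $D_j\leq|Z_j^*|$, and summing
over $j$ gives~\eqref{eq:detached}.

Finally, we expand $w_{j-1}=\sum_{i<j}a_i$ and bound each component of the
mixture separately:
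\[
 \Phi=\sum_{j=0}^Ja_j|\Lambda_j|+\sum_{j=1}^Jw_{j-1}D_j
 =\sum_{i=0}^Ja_i\Big(|\Lambda_i|+\sum_{j=i+1}^JD_j\Big)
 \leq13\sum_{i=0}^Ja_i|G_i|=13W.\qedhere
\]
\end{proof}

\section{The Statistic Approximates the Cost}\label{sec:expect}

We now average over the marks. The scales beyond $J$ are replaced by a linear
term, which plays the role of the linear part of the sketch in~\cite{CG}.
Define
\[
 \Psi:=\Phi+nc_J,\qquad\mu:=\E[\Psi].
\]
For a random variable $V$ we write $\|V\|_2=\E[V^2]^{1/2}$.

\begin{lemma}\label{lem:randomcover}
There is a cover, determined by the marks, that has at most $2n$ members and
whose weight satisfies $\E[W]\leq2\cdot16^z\,\OPT$ and
$\|W\|_2\leq3\cdot16^z\,\OPT$.
\end{lemma}
\begin{proof}
Fix an optimal solution, and let $d_p$ be the distance from $p$ to the center of
its cluster. For $p\in P_0$, let $\ell(p)$ be the largest $j\leq J$ with
$p\in P_j$. The cover has two kinds of members.
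\begin{enumerate}
\item For each cluster $C$ that meets $P_0$, the center $y_C$, with height
  $\max_{p\in C\cap P_0}\ell(p)$.
\item Each point $p\in P_0$ with $d_p>\rho_{\ell(p)}/16$, with height $\ell(p)$.
\end{enumerate}
A point $p\in P_j$ is either a member of height $\ell(p)\geq j$, or is within
$\rho_{\ell(p)}/16\leq\rho_j/16$ of its center, whose height is at least $j$. So
this is a cover.

Let $W_1$ and $W_2$ be the total weights of the two kinds. A cluster $C$
contributes $\sum_{j\leq J}a_j\one[C\cap P_j\neq\emptyset]$ to $W_1$.
By~\eqref{eq:softcap} and Lemma~\ref{lem:scales}(c),
\[
 \E[W_1]=\sum_C\tilde f(|C|)\leq3\sum_Cf(|C|).
\]
Since $w_j\Pr[p\in P_j]\leq w_j/s_j=c_j$, and the $c_j$ decrease by a factor of
at least $2$,
\[
 \E[W_2]\leq\sum_p\ \sum_{j:\rho_j<16d_p}c_j\leq2\cdot16^z\sum_pd_p^z .
\]
Adding the two bounds gives the bound on $\E[W]$.

Each $W_i$ is a sum of independent terms, one per cluster or one per point. The
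terms lie in $[0,w_J]\subseteq[0,\OPT]$. Hence
\[
 \E[W_i^2]\leq\E[W_i]^2+\OPT\cdot\E[W_i]\leq(\E[W_i]+\OPT/2)^2,
\]
and $\|W\|_2\leq\E[W]+\OPT\leq3\cdot16^z\,\OPT$.
\end{proof}

From here on, $G$ and $W$ refer to this cover.

\begin{theorem}\label{thm:mean}
For every metric space and every order of the points,
\[
 \frac{\OPT}{9\cdot4^z}\leq\mu\leq27\cdot16^z\,\OPT
 \qquad\text{and}\qquad\|W\|_2\leq27\cdot64^z\mu .
\]
\end{theorem}
\begin{proof}
Theorem~\ref{thm:cover}, Lemma~\ref{lem:randomcover}, and
Lemma~\ref{lem:scales}(b) give $\mu\leq(26\cdot16^z+2^z)\OPT$, which implies the
upper bound.

For the lower bound, consider a point $p$ with $j=j(p)\leq J$. Suppose that
$1/(2s_j)<Y_p\leq1/s_j$, and that all other points of $B(p,\rho_j)$ have marks
above $1/s_j$. Then $p$ is $j$-isolated, because $s_{j+1}\geq2s_j$ when $j<J$.
Since $|B(p,\rho_j)|\leq s_j$, this event has probability at least
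\[
 \frac{e^{-1/s_j}}{2s_j}\cdot e^{-(|B(p,\rho_j)|-1)/s_j}\geq\frac1{2e\,s_j}.
\]
So $p$ contributes at least $w_j/(2e\,s_j)=r_p^z/(2e)$ to the expectation of the
sum in Lemma~\ref{lem:isolated}. The points with $j(p)=J+1$ have $r_p^z\leq c_J$
and are accounted for by the term $nc_J$. By Lemma~\ref{lem:radii},
\[
 \mu\geq\frac1{2e}\sum_pr_p^z\geq\frac{\OPT}{2e(2^z+4^z)}
 \geq\frac{\OPT}{9\cdot4^z}.
\]
Combining this with Lemma~\ref{lem:randomcover} bounds $\|W\|_2$.
\end{proof}

\section{The Sketch for Facility Location}\label{sec:sketch}

It remains to estimate $\Psi$ in one pass. Algorithm~\ref{alg:sketch} maintains
a weighted sample of the current leaders, each with its heir, and lowers the
sampling rate $\theta$ whenever the sample exceeds a capacity $K$. It keeps all
scales up to $J_N$, as $J$ is known only at query time. We prove the following
main theorem.

\begin{theorem}\label{thm:main}
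Fix $z\geq1$ and let $\alpha=300\cdot64^z$. For every metric space, every $f$ as
in Section~\ref{sec:prelim}, and every $0<\delta\leq1/2$, there is a one-pass
algorithm that reads any insertion-only stream of at most $N$ points and outputs
a value $\widehat{\OPT}$ with
\[
 \Pr\big[\OPT\leq\widehat{\OPT}\leq\alpha\cdot\OPT\big]\geq1-\delta .
\]
It stores $O(\log N\log(1/\delta))$ points and words at all times, and makes
$O(\log N\log(1/\delta))$ distance evaluations per update. The hidden constants
depend only on $z$.
\end{theorem}

\begin{algorithm2e}[t]
\caption{Facility Location Sketch}\label{alg:sketch}
\DontPrintSemicolon
\tcp{{\bf Initialize}}
\KwIn{capacity $K$; the tables $s_j,w_j$ for $0\leq j\leq J_N$}
$\Rec\gets\emptyset$;\quad $\theta\gets1$;\quad $n\gets0$\;
\tcp{{\bf Process point} $p$}
$n\gets n+1$;\quad draw $Y\sim\Exp(1)$\;
$\ell\gets$ the largest $j\leq J_N$ with $Y\leq1/s_j$, or $-1$ if there is none\;
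\ForEach{$(q,j,u,h,b)\in\Rec$}{
  \uIf{$j\leq\ell$ and $\dist(p,q)\leq\rho_j$}{
    delete the record \tcp*[r]{$q$ is no longer a $j$-leader}}
  \ElseIf{$1\leq j\leq\ell+1$}{
    \uIf{$\dist(p,q)\leq\rho_j/2$}{
      $h\gets p$;\quad $b\gets1$ \tcp*[r]{new heir}}
    \ElseIf{$\dist(p,h)\leq\rho_{j-1}$}{
      $b\gets0$ \tcp*[r]{$h$ is no longer a $(j-1)$-leader}}}}
\For{$j=0,\ldots,\ell$}{
  draw $u$ uniformly from $[0,1]$\;
  \lIf{$u\leq\theta w_j$}{add $(p,j,u,p,1)$ to $\Rec$}}
\While{$|\Rec|>K$}{
  $\theta\gets\theta/2$;\quad delete all records with $u>\theta w_j$\;}
\tcp{{\bf Estimate}}
$J\gets$ the largest $j$ with $s_j\leq n$\;
\Return{$\displaystyle nc_J+\sum_{(q,j,u,h,b)\in\Rec,\ j\leq J}
  \frac{w_j-b\,w_{j-1}}{\min\{1,\theta w_j\}}$}\;
\end{algorithm2e}

\subsection{The Content of the Sketch}

Each pair $(q,j)$ with $q\in P_j$ has an independent uniform seed $u_{q,j}$. We
say that the pair is \emph{$\theta$-sampled} if $u_{q,j}\leq\theta w_j$. Rates
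$\theta$ are always taken from $\{1,1/2,1/4,\ldots\}$. At rate $1$ all pairs are
sampled, because $w_j\geq1$. Let $L_t(\theta)$ be the number of $\theta$-sampled
pairs $(q,j)$, over all $j\leq J_N$, such that $q$ is a $j$-leader of the first
$t$ points.

\begin{lemma}\label{lem:invariant}
After each update, $\Rec$ has one record for each $\theta$-sampled pair $(q,j)$
such that $q$ is currently a $j$-leader, and no other records. For $j\geq1$, the
field $h$ is the heir of $q$, and $b=1$ exactly when $q$ is attached. If
$L_t(\theta')\leq K$ for all $t$, then the rate never drops below $\theta'$.
\end{lemma}
\begin{proof}
We use induction on the number of points. A new point $p$ lies in $P_j$ exactly
when $j\leq\ell$. It ends the leadership of the $j$-leaders within $\rho_j$ of
it for these $j$, and of no others. A point that stops being a leader never
becomes one again, and $\theta$ never increases, so a deleted record is never
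needed later.

For a surviving record with $j\geq1$, the point $p$ matters only if
$p\in P_{j-1}$. If $p\in B(q,\rho_j/2)$, then $p$ becomes the heir, and it is a
$(j-1)$-leader since nothing follows it. Otherwise the heir is unchanged, and
$p$ ends its leadership exactly when $\dist(p,h)\leq\rho_{j-1}$. The point $p$
itself is a $j$-leader for all $j\leq\ell$, and for $j\geq1$ it is attached and
is its own heir. These are the updates that the algorithm performs. Lastly, the
rate is halved from $\theta'$ at time $t$ only if $L_t(\theta')>K$.
\end{proof}

\subsection{Accuracy of the Estimate}

For a fixed rate $\theta$, the inverse-probability estimator of $\Phi$ is
\[
 \widehat\Phi_\theta=\sum_{j=0}^J\ \sum_{q\in\Lambda_j}
 \frac{v(q,j)\,\one[u_{q,j}\leq\theta w_j]}{\min\{1,\theta w_j\}} .
\]
By Lemma~\ref{lem:invariant}, the algorithm returns $nc_J+\widehat\Phi_\theta$
for its final rate $\theta$. This rate depends on the seeds, so we control all
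sufficiently high rates together.

\begin{lemma}\label{lem:sampling}
Let $K\geq J+1$. There is a rate $\theta^*>1/(32N^2)$, determined by the marks,
with the following properties.
\begin{enumerate}
\item[(a)] With probability at least $1-4/K-N2^{-K/4}$, we have
  $L_t(\theta^*)\leq K$ for all $t$.
\item[(b)] The error
  $M:=\max_{\theta\geq\theta^*}|\widehat\Phi_\theta-\Phi|$ satisfies
  $\E[M^2]\leq416(J+1)\,\E[W^2]/K$.
\end{enumerate}
\end{lemma}

The calculation appears in Appendix~\ref{app:sketch}. It relies on the second
statement of Theorem~\ref{thm:cover}: one cover bounds the number of leaders at
all times.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $R=\lceil10\,(3780\cdot64^z)^2\rceil$ and
$K=416R\,(\lceil\log_2N\rceil+1)$. Run $R$ independent copies of
Algorithm~\ref{alg:sketch}, each with its own marks and seeds, and let $T$ be the
average of their outputs. Let $\Psi^{(i)}$ and $M^{(i)}$ denote $\Psi$ and $M$ in
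copy $i$.

For this $K$, we have $4/K+N2^{-K/4}\leq1/(10R)$. So with probability at least
$9/10$, the event of Lemma~\ref{lem:sampling}(a) holds in every copy. In that
case every copy ends with $\theta\geq\theta^*$, and
\[
 |T-\mu|\leq V:=\Big|\frac1R\sum_i\Psi^{(i)}-\mu\Big|+\frac1R\sum_iM^{(i)} .
\]
The variance of $\Psi$ is at most $\E[\Phi^2]\leq169\,\E[W^2]$ by
Theorem~\ref{thm:cover}, and $\|M\|_2\leq\|W\|_2/\sqrt R$ by
Lemma~\ref{lem:sampling}(b). Using Theorem~\ref{thm:mean},
\[
 \|V\|_2\leq\frac{14\,\|W\|_2}{\sqrt R}\leq\frac{378\cdot64^z}{\sqrt R}\,\mu .
\]
Markov's inequality for $V^2$ gives $\Pr[V>\mu/10]\leq1/10$. Hence
$0.9\mu\leq T\leq1.1\mu$ with probability at least $4/5$. When this holds,
Theorem~\ref{thm:mean} gives
\[
 \OPT\leq10\cdot4^z\,T\leq297\cdot64^z\,\OPT .
\]
We output the median of $O(\log(1/\delta))$ independent repetitions of
$10\cdot4^z\,T$.

A copy holds at most $K+J_N+1=O(\log N)$ records, even during an update. A record
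consists of two points and $O(1)$ words, and costs at most two distance
evaluations per update. A copy whose rate falls below $1/(32N^2)$ can stop and
return $0$, since this happens only outside the event of
Lemma~\ref{lem:sampling}(a).
\end{proof}

\begin{remark}
Marks and seeds are only compared with the numbers $1/s_j$ and $\theta w_j$, which
lie in a range polynomial in $N$. Words of $O(\log N)$ bits therefore suffice.
For points of $\{1,\ldots,\Delta\}^d$ under any fixed norm and constant $\delta$,
the space is $O\big((d\log\Delta+\log N)\log N\big)$ bits. No hash function or
random oracle is needed.
\end{remark}

\begin{remark}
A point with integer multiplicity $\omega$ can be processed in one step, by
drawing $Y\sim\Exp(\omega)$ and adding $\omega$ to $n$. Indeed, among $\omega$
consecutive copies, only the last copy in each $P_j$ remains a $j$-leader, it is
attached if $j\geq1$, and the effect on older records depends only on the
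smallest mark. Here $N$ bounds the total multiplicity.
\end{remark}

\subsection{Sliding Windows}

A leader and its heir depend only on the future of the leader. The records of a
suffix of the stream are therefore among the records of the whole stream.

\begin{theorem}\label{thm:window}
With $O(\log^2N\log(1/\delta))$ points and words, a one-pass sketch can answer
the following query at any time: given $n$, estimate $\OPT$ for the last $n$
points. Each fixed query has the guarantee of Theorem~\ref{thm:main}.
\end{theorem}
\begin{proof}
In each copy, keep a separate set of records for each of the $O(\log N)$ rates
$\theta>1/(32N^2)$, using the same marks and seeds for all rates. Each record
also stores the arrival time of $q$. Update each set as in
Algorithm~\ref{alg:sketch}, but keep its rate fixed. While the set has more than
$K$ records, evict an oldest one. Let $e_\theta$ be the latest arrival time of a
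record evicted in this way, initially $0$.

Consider a window that starts at time $t_0$. Take the largest rate with
$e_\theta<t_0$, and compute the estimate from its records with arrival time at
least $t_0$. If there is no such rate, return $0$.

Apply the analysis to the window as a stream of its own. If $e_\theta<t_0$, then
no record of the window was evicted at rate $\theta$, and the estimate equals
$nc_J+\widehat\Phi_\theta$. If $e_\theta\geq t_0$, then at some time the set had
more than $K$ records, the oldest of which belonged to the window. All of them
then belonged to the window, so $L_t(\theta)>K$ for some $t$. On the event of
Lemma~\ref{lem:sampling}(a), the chosen rate is thus at least $\theta^*$. The
proof of Theorem~\ref{thm:main} uses nothing else about the rate.
\end{proof}

\subsection{Estimating Clustering Costs}

Let $\OPT_k$ be the minimum of $\sum_{p\in P}\dist(p,F)^z$ over sets
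$F\subseteq X$ of at most $k$ centers. This is the $k$-median cost for $z=1$ and
the $k$-means cost for $z=2$.

\begin{corollary}\label{cor:kmedian}
Suppose that all nonzero distances in $X$ lie in $[1,\Delta]$, and let
$L=\log_2(2N\Delta)$. There is a one-pass sketch of
$O(L\log N\log(L/\delta))$ points and words such that, with probability at least
$1-\delta$, it returns for every $1\leq k\leq N$ a value $T_k$ with
\[
 \OPT_{\lfloor2\alpha k\rfloor}\leq T_k\leq4\alpha\cdot\OPT_k .
\]
\end{corollary}
\begin{proof}
Let $U(\lambda)=\min_{k}(\lambda k+\OPT_k)$ be the uniform facility location cost
at price $\lambda$. Put $\lambda_0=1/(4\alpha N)$. Run Theorem~\ref{thm:main} for
the $O(L)$ prices $\lambda_0,2\lambda_0,4\lambda_0,\ldots$, up to the first one
above $N\Delta^z$. By a union bound, we may assume that all estimates satisfy
$U(\lambda)\leq\widehat U(\lambda)\leq\alpha U(\lambda)$.

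Given $k$, take the smallest of these prices with
$\widehat U(\lambda)\leq2\alpha\lambda k$. Every price $\lambda\geq\OPT_k/k$
passes this test, including the largest. For the chosen price, an optimal
solution has at most $2\alpha k$ facilities and connection cost at most
$2\alpha\lambda k$. If $\lambda=\lambda_0$, this cost is below $1$ and hence zero,
and we return $0$. Otherwise $\lambda/2$ failed the test, so
$\lambda<2\,\OPT_k/k$, and we return $2\alpha\lambda k$.
\end{proof}

\section{Conclusion}

A logarithmic number of stored points suffices to estimate the facility location
cost of an insertion-only stream within a constant factor, in any metric space
and for any concave sublinear facility cost. Exponential marks turn the cost into
a count of leaders, and heirs prevent a cluster from being counted again at every
scale. Two questions remain. One is the best constant achievable in
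polylogarithmic space. The other is whether a constant factor is possible in
high-dimensional Euclidean streams with deletions, where a discarded point can
become a leader again.

\appendix

\section{Proofs Deferred from Section~\ref{sec:prelim}}\label{app:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:scales}]
(a) Since $\varphi(1)=c_0=1$, we have $s_0=w_0=1$. By continuity,
$\varphi(s_j)=c_j$, so $w_j=s_jc_j$. The $s_j$ increase with $j$ and $f$ is
nondecreasing, so $a_j\geq0$. It follows that
$s_{j+1}=w_{j+1}/c_{j+1}\geq2^zw_j/c_j\geq2s_j$.

(b) As $\varphi$ is nonincreasing, $s_j\leq n$ is equivalent to
$\varphi(n)\leq c_j$, and hence to $j\leq J$. In particular,
$w_J=f(s_J)\leq f(n)$. Every solution has facility cost
$\sum_C|C|\varphi(|C|)\geq n\varphi(n)=f(n)$. The maximality of $J$ gives
$\varphi(n)>c_{J+1}=2^{-z}c_J$, so $nc_J\leq2^zf(n)$.

(c) Let $i$ be the largest index with $s_i\leq\nu$. The terms with $j\leq i$
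contribute at most $\sum_{j\leq i}a_j=w_i\leq f(\nu)$. If $i<J$, the remaining
terms contribute at most
\[
 \sum_{j=i+1}^J\frac{w_j\nu}{s_j}=\nu\sum_{j=i+1}^Jc_j\leq2\nu c_{i+1}
 =2\nu\,\varphi(s_{i+1})\leq2\nu\,\varphi(\nu)=2f(\nu).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:radii}]
Scan the points in nondecreasing order of $r_p$. Open a facility at $p$ unless a
facility is already open within distance $4r_p$. If $p$ is opened after $p'$,
then $\dist(p,p')>4r_p\geq2r_p+2r_{p'}$. So the balls $B(p,2r_p)$ around the open
facilities are disjoint.

If $p$ is open and $q\in B(p,2r_p)$, then $r_q\geq r_p$. Otherwise
$r_q\leq r_p/2$, and $q$ was scanned before $p$. After that step, a facility was
open within $4r_q\leq2r_p$ of $q$, and so within $4r_p$ of $p$. This contradicts
the opening of $p$.

Assign all of $B(p,2r_p)$ to $p$, for each open $p$. Assign every remaining point
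$q$ to a facility that prevented it from opening. In the resulting cluster $C$ of
a facility $p$, every $q\in C$ satisfies $r_q\geq r_p$ and $\dist(q,p)\leq4r_q$.
The connection cost of $C$ is therefore at most $4^z\sum_{q\in C}r_q^z$.

If $j(p)=0$, then $\varphi(|C|)\leq1=r_p^z$. If $j=j(p)\geq1$, the definition of
$j(p)$ gives $|C|\geq|B(p,\rho_{j-1})|>s_{j-1}$, so
$\varphi(|C|)\leq c_{j-1}=2^zr_p^z$. In both cases
\[
 f(|C|)=|C|\,\varphi(|C|)\leq2^z\sum_{q\in C}r_q^z .
\]
Summing over the clusters completes the proof.
\end{proof}

\section{Proofs Deferred from Section~\ref{sec:leaders}}\label{app:leaders}

\begin{proof}[Proof of Lemma~\ref{lem:nets}]
Start with $Z_{-6}=\emptyset$. For $j=-5,-4,\ldots$, extend $Z_{j-1}$ to a maximal
subset $Z_j\subseteq H$ whose points are pairwise more than $\rho_j/8$ apart. By
maximality, every point of $H$ is within $\rho_j/8$ of $Z_j$.

Fix $j\geq1$. The points of $Z_{j-6}$ are pairwise more than
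$\rho_{j-6}/8=8\rho_j$ apart. For each $x\in Z_j^*\cap Z_{j-6}$, choose another
point $x'\in Z_j$ within $3\rho_j$ of $x$. Then $x'\notin Z_{j-6}$. Different
points $x$ give different points $x'$, since otherwise two points of $Z_{j-6}$
would be within $6\rho_j$. Hence
\[
 |Z_j^*|=|Z_j^*\cap Z_{j-6}|+|Z_j^*\setminus Z_{j-6}|
 \leq2\,|Z_j\setminus Z_{j-6}| .
\]
The sets $Z_j$ are nested, so each point of $H$ lies in $Z_j\setminus Z_{j-6}$ for
at most six values of $j$. The sum over $j\geq1$ is at most $12|H|$.
\end{proof}

\section{Proofs Deferred from Section~\ref{sec:sketch}}\label{app:sketch}

\begin{proof}[Proof of Lemma~\ref{lem:sampling}]
Let $\theta^*$ be the largest rate with $\theta^*(J+1)W\leq K/8$. If
$\theta^*<1$, then maximality gives
\begin{equation}\label{eq:rate}
 \frac1{\theta^*}<\frac{16(J+1)W}{K}.
\end{equation}
The cover has at most $2N$ members, each of weight at most $f(N)\leq N$. So
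$W\leq2N^2$, and $\theta^*>1/(32N^2)$.

(a) Condition on the marks and fix a time $t$. The number of $\theta^*$-sampled
leaders at scales $j\leq J$ is a sum of independent indicators. By
Theorem~\ref{thm:cover} and the inequality $w_j|G_j|\leq W$, its mean is at most
\[
 \sum_{j=0}^J\theta^*w_j|G_j|\leq\theta^*(J+1)W\leq K/8 .
\]
By the Chernoff bound, it reaches $K/2$ with probability at most
$(e/4)^{K/2}\leq2^{-K/4}$. We take a union bound over the at most $N$ times.

The scales above $J$ contribute at most $\sum_{j>J}|P_j|$ pairs at every time. By
Lemma~\ref{lem:scales}(a,b), this quantity has expectation at most
$\sum_{j>J}n/s_j\leq2$. It reaches $K/2$ with probability at most $4/K$. Outside
these events, $L_t(\theta^*)\leq K$ for all $t$.

(b) Condition on the marks again. For a fixed rate $\theta$, the estimator
$\widehat\Phi_\theta$ is a sum of independent terms and has mean $\Phi$. A term
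with $\theta w_j\geq1$ is deterministic. Any other term has variance at most
$v(q,j)^2/(\theta w_j)\leq v(q,j)/\theta$. So the variance of
$\widehat\Phi_\theta$ is at most $\Phi/\theta$, and it is zero for $\theta=1$.

If $\theta^*=1$, then $M=0$. Otherwise, we bound the maximum of the squared errors
by their sum, and use~\eqref{eq:rate} and $\Phi\leq13W$:
\[
 \E[M^2\mid\text{marks}]\leq\sum_{\theta\geq\theta^*}\frac\Phi\theta
 \leq\frac{2\Phi}{\theta^*}\leq\frac{32(J+1)\Phi W}{K}
 \leq\frac{416(J+1)W^2}{K}.
\]
Taking the expectation over the marks gives (b).
\end{proof}

\end{document}
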